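# Tight Approximation Ratios for Fully Dynamic Consistent Submodular Maximization

Claude

*Autonomous unpublished manuscript*

## Abstract

A consistent algorithm keeps a valuable solution over a changing ground set and modifies few of its elements after each operation. For monotone submodular maximization over a rank-$k$ matroid, under insertions and deletions, the best known guarantee is a $1/4-O(\varepsilon)$ approximation with $O(\varepsilon^{-2}\log k)$ changes per step. We give a polynomial-time $1/2-\varepsilon$ approximation whose worst-case number of changes depends only on $\varepsilon$. The ratio is optimal: a $1/2+\varepsilon$ approximation needs $\Omega(\varepsilon^2k^{\varepsilon})$ changes per step, even without deletions and with unlimited computation. For cardinality constraints, we raise the fully dynamic ratio from $1/2-\varepsilon$ to $2-\sqrt2-\varepsilon$ in polynomial time, and to $2/3-\varepsilon$ with unlimited computation. Both match known insertion-only barriers.

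## 1 Introduction

Summaries and recommendation lists are often chosen by maximizing a submodular function over data that keeps changing. Recomputing them after each update may replace the entire solution, which is undesirable for their users. Dütting et al. (2024, 2025) formalized this concern as *consistency*, for insertion-only streams and cardinality constraints. Dütting et al. (2026) extended the model to deletions and matroids, and gave the first constant-factor approximations with sublinear consistency there. In this paper, we determine the best ratios achievable in their model with constant consistency.

**Problem Formulation.** An oblivious adversary fixes a monotone submodular function $f$, a matroid of rank $k$, and a stream of $n$ insertions and deletions. Deleted elements do not return. Let $X_t$ be the set of active elements after operation $t$, with $X_0=\emptyset$, and let $\mathrm{OPT}_t$ be its most valuable independent subset. The algorithm maintains an independent set $\mathrm{ALG}_t\subseteq X_t$ and is judged on two criteria.

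- **Approximation:** it is an $\alpha$-approximation if $\mathbb E[f(\mathrm{ALG}_t)]\ge\alpha f(\mathrm{OPT}_t)$ for every $t$.
- **Consistency:** it is $C$-consistent if $|\mathrm{ALG}_t\triangle \mathrm{ALG}_{t-1}|\le C$ for every $t$ and every outcome of its randomness.

**Our Results.** The main theorem of Dütting et al. (2026) is a $1/4-O(\varepsilon)$ approximation for matroids with consistency $O(\varepsilon^{-2}\log k)$. For cardinality constraints they obtain $1/2-O(\varepsilon)$ with consistency $O(\varepsilon^{-2})$. We prove the following for every fixed $\varepsilon>0$.

- For matroids, there is a polynomial-time $1/2-\varepsilon$ approximation with consistency $(1/\varepsilon)^{O(1/\varepsilon)}$, independent of $k$ and $n$ (Theorem 4.7).
- No algorithm with consistency $k^{o(1)}$ achieves $1/2+\varepsilon$, even for coverage functions, partition matroids and insertion-only streams (Theorem 4.8).
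- For cardinality constraints, consistency $O(\varepsilon^{-3})$ suffices for $2-\sqrt2-\varepsilon$ in polynomial time, and for $2/3-\varepsilon$ with unlimited computation (Theorem 5.1).

The last two ratios are optimal, by the lower bounds of Fu et al. (2026) and Dütting et al. (2025), respectively. Deletions therefore do not affect the optimal ratio, while passing from cardinality constraints to matroids does. Our dependence on $\varepsilon$ is worse than that of Dütting et al. (2026). We leave open whether consistency $\mathrm{poly}(1/\varepsilon)$ is attainable for matroids.

**Technical Overview.** The framework of Dütting et al. (2026) has $O(\log k)$ robustness levels, each recomputed periodically. We index levels by *marginal value* instead. Each level runs local search on a capped version of $f$, conditioned on the levels of smaller value. Small elements thus never rely on large ones, whose deletion could invalidate many choices at once. Randomly placed gaps separate the levels, so large elements displace only a negligible part of the small ones. This preserves the factor $1/2$ of local search.

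To remove the factor $\log k$, a level replaces its set only if that set is damaged or can be improved substantially, and each deletion is charged to a single level. This gives constant amortized change. The actual solution follows the levels at constant speed, serving larger values first. Randomly shifted clocks ensure that, at any fixed time, the part still waiting has small expected value.

Several ingredients are borrowed. Capping is due to Edmonds (1970), and the local-search analysis to Fisher et al. (1978). Gaps between weight classes appear in dynamic matching (Gupta and Peng, 2013), and amortized local search in dynamic submodular cover (Gupta and Levin, 2020). Randomizing the transition times is an idea of Dütting et al. (2025, 2026).

**Related Work.** For insertion-only streams and cardinality constraints, Dütting et al. (2025) proved the tight ratio $2/3$ and a polynomial-time ratio $0.51$. Fu et al. (2026) showed that the threshold with polynomially many queries is $2-\sqrt2$. Balkanski et al. (2026) study the variant where the stream is known in advance.

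For matroids without deletions, the swapping algorithm of Chakrabarti and Kale (2015) is a consistent $1/4$ approximation. The ratio $0.3178$ is known for partition matroids with free disposal (Chan et al., 2018), and for general matroids in streaming (Feldman et al., 2022). To our knowledge, Theorem 4.7 is new even for insertion-only streams.

Other work on dynamic matroid constraints has different goals. Banihashem et al. (2026) obtain $1/4-\varepsilon$ with polylogarithmic update time. Buchbinder et al. (2025) and Feldman et al. (2026) compare the total number of changes with that of an offline algorithm, rather than bounding each step.

## 2 Preliminaries

We write $f(A\mid B)=f(A\cup B)-f(B)$ and normalize $f(\emptyset)=0$. As in Dütting et al. (2026), the algorithm knows $k$ and may query value and independence oracles on the elements inserted so far, including deleted ones. We assume exact arithmetic and sampling, and break ties by a fixed rule. For a sequence $x$ we write $x(s,t]=\sum_{s<u\le t}x(u)$, where terms with $u\le0$ are zero.

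Let $g$ be normalized, monotone and submodular. Its *cap* at $\lambda>0$ is
$$g^\lambda(S)=\min_{A\subseteq S}\{g(A)+\lambda|S\setminus A|\}.$$
We call a minimizer a *$\lambda$-core* of $S$. A vector $w\in\mathbb R^S_{\ge0}$ is *$g$-feasible* if $w(A)\le g(A)$ for all $A\subseteq S$. For example, the marginals of $S$ along any ordering form a $g$-feasible vector of total weight $g(S)$.

We use three classical facts (Edmonds, 1970; Schrijver, 2003, Chapters 44–45). The function $g^\lambda$ is normalized, monotone and submodular. Its values and cores are computable in polynomial time. Finally,
$$g^\lambda(S)=\max\{w(S): w\in[0,\lambda]^S\text{ is }g\text{-feasible}\}.\tag{1}$$

The following properties are then immediate from the definition.

- Every marginal of $e$ under $g^\lambda$ is at most $\min\{\lambda,g(e)\}$.
- For $c\ge1$, we have $g^\lambda\le g^{c\lambda}\le\min\{g,\,c\,g^\lambda\}$.
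- If $g\le h+\delta$ on all sets, then $g^\lambda\le h^\lambda+\delta$.
- A $\lambda$-core $A$ of $S$ satisfies $g^\lambda(A)=g(A)$ and $\lambda|S\setminus A|\le g^\lambda(S)$.

In the algorithms, $1/\varepsilon$ is an integer larger than a suitable absolute constant. The $O$-notation hides absolute constants only.

## 3 A Framework Based on Value Levels

The framework has three components: a family of levels, a local-search routine, and a scheduling routine. We describe them in turn and then combine them.

**Levels.** Set $\eta=\varepsilon^2$ and $K=\eta^{-3/\varepsilon}$. Each level $j\in\mathbb Z$ draws $c_j\in\{0,\dots,1/\varepsilon-1\}$ and $\theta_j\in[0,1)$, uniformly and independently. Its cap, core threshold and floor are, respectively,
$$\Lambda_j=K^j\eta^{-3c_j},\qquad H_j=\Lambda_j/\eta,\qquad \varphi_j=\Lambda_{j-1}/\eta^2 .$$
They satisfy
$$K^{j-1}\le\eta^2\varphi_j,\qquad \Lambda_j\le H_j\le \eta^2K^{j+1},\qquad \sum_{i<j}H_i\le2\eta\varphi_j.\tag{2}$$
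The *range* of level $j$ is $I_j=(\varphi_j/\eta,\Lambda_j]$. A fixed number in $(K^j,K^{j+1}]$ lies in the *gap* $(\Lambda_j,\Lambda_j/\eta^3]$ with probability $\varepsilon$, and otherwise lies in $I_j\cup I_{j+1}$.

After operation $t$, level $j$ holds an independent set $T_j(t)$, which may contain deleted elements. Define
$$F_j(t)=\bigcup_{i<j}T_i(t),\qquad g_{j,t}=f(\,\cdot\mid F_j(t)),\qquad P_{j,t}(S)=g_{j,t}^{\Lambda_j}(S)-\varphi_j|S|.$$
The level also stores three numbers. The numbers $a_j$ and $b_j$ are the $g$-value and the $P$-value that its set had when it was installed. The number $\Delta_j$ is the damage accumulated since then. Initially $T_j=\emptyset$ and $a_j=b_j=\Delta_j=0$.

Damage has two sources. The first is a change in a lower level. If level $j$ installs a set at time $t$, let
$$r_j(t)=\max\{a_j(t-1),\ g_{j,t-1}(T_j(t-1))\}+a_j(t),$$
and otherwise let $r_j(t)=0$. The *drift* of level $j$ is $\delta_j(t)=\sum_{i<j}r_i(t)$.

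The second source is a deletion. If operation $t$ deletes $e$, we *charge* it to the lowest level $j$ with $e\in T_j(t-1)$, if there is one. The *damage* $d_j(t)$ equals $\delta_j(t)$, plus $H_j$ if operation $t$ is charged to $j$. It is at most
$$\sigma_j(t)=K^{j+1}+\delta_j(t).$$

**Local-Search Routine.** The routine $\text{Search}(h,\varphi,Y,S_0)$ takes a normalized monotone submodular function $h$, a floor $\varphi>0$, a set $Y$ of candidates and an independent set $S_0$. Let $P(S)=h(S)-\varphi|S|$. Starting from $S=S_0$, it applies the following moves until neither is available.

- *Drop:* remove an element $e\in S$ with $h(e\mid S-e)<\varphi$.
- *Insert:* for some $o\in Y\setminus S$ with $h(o\mid S)\ge\varphi$, move to an independent set $S+o$ or $S+o-e$ that increases $P$ by at least $\varepsilon h(o\mid S)$.

**Lemma 3.1.** *The output $S$ has the following properties.*

1. *$h(A)\ge\varphi|A|$ for all $A\subseteq S$.*
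2. *$h(S\mid S_0)\le (P(S)-P(S_0))/\varepsilon$.*
3. *$(1-\varepsilon)h(O\mid S)\le h(S)+\varphi|O|$ for every independent $O\subseteq Y$.*

The proofs of this section are in Appendix A.1.

**Scheduling Routine.** We measure the value available to level $j$ by
$$U_j(t)=\max\big\{g_{j,t}^{K^{j+1}}(O)-K^{j-1}|O| : O\subseteq X_t\text{ independent}\big\}.$$
The algorithm uses an estimate $W_j$ of it, with $W_j(0)=0$. For $h=g_{j,t}^{K^{j+1}}$ and $B=\text{Search}(h,2K^{j-1},X_t,\emptyset)$, it sets
$$W_j(t)=\max\{h(B)/2,\ W_j(t-1)-\sigma_j(t)\}.$$
The *clock* of level $j$ starts at $\theta_j$. At time $t$ it advances by $\min\{1,\sigma_j(t)/(\eta W_j(t))\}$, which we read as $1$ if $W_j(t)=0$. The level *rings* whenever the integer part of its clock increases. The advances depend only on the stream and on the random variables of the levels below $j$.

**The General Framework.** Consider the pairs $(e,j)$ with $e\in T_j(t)\cap X_t$, and treat pairs with the same element as parallel copies in the matroid. Order the pairs by decreasing level, and within a level by insertion time. The *target* $G(t)$ is their greedy basis in this order. The algorithm keeps an independent set $Z$ of pairs, initially empty, and moves it toward the target.

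> **Algorithm Value-Levels** (operation $t$)
>
> 1. For each level $j$, in increasing order, add $d_j(t)$ to $\Delta_j$ and advance the clock. If the level rings:
>    - Let $Y=\{e\in X_t: f(e)\le kK^{j+2}\}$ and $S=\text{Search}(g_{j,t}^{\Lambda_j},\varphi_j,Y,T_j\cap X_t)$.
>    - Let $S'$ be an $H_j$-core of $S$ with respect to $g_{j,t}$.
>    - If $\Delta_j>\eta a_j$ (*expiry*) or $P_{j,t}(S')>b_j+\eta a_j$ (*improvement*), install $S'$. That is, set $T_j=S'$, $a_j=g_{j,t}(S')$, $b_j=P_{j,t}(S')$ and $\Delta_j=0$.
> 2. Remove from $Z$ the pair of the deleted element, if any.
> 3. Repeat $2K^5$ times, or until $G(t)\subseteq Z$: add the first pair of $G(t)\setminus Z$ to $Z$. If this creates a circuit, remove a pair of the circuit that is not in $G(t)$.
> 4. Output the elements of $Z$ as $\mathrm{ALG}_t$.

An element $e$ can enter level $j$ only if $K^{j-1}\le f(e)\le kK^{j+2}$. Hence only finitely many levels are ever nonempty, all other levels have $r_j=0$, and the process is well defined.

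**Lemma 3.2.** *Fix a level and omit its index. The following hold in every realization and for every $t\ge 1$.*

1. *We have $|g_t-g_{t-1}|\le\delta(t)$ on all sets, $|U(t)-U(t-1)|\le\sigma(t)$, and $W(t)\le U(t)$. Moreover, $W(s)\le W(t)+\sigma(s,t]$ for $s\le t$.*
2. *Every independent $O\subseteq X_t$ satisfies $g_t^H(O)\le5W(t)+\eta\varphi|O|$.*
3. *Once $d(t)$ has been added to $\Delta$, both before and after a possible installation, we have $\varphi|T|\le a$, $0\le b\le a$, and*
$$g_t(T)\le a+\Delta,\qquad g_t^H(T\cap X_t)\ge a-\Delta,\qquad P_t(T\cap X_t)\ge b-\Delta .$$
4. *If $s\le t$ is the last ring, then $\sigma(s,t]\le2\eta W(t)$. Moreover, $a(t)\le6W(t)$, $\Delta(t)\le8\eta W(t)$ and $g_t(T(t))\le7W(t)$.*

## 4 Matroid Constraint

### 4.1 Analysis of Value-Levels

Fix a time $t\ge1$, which we omit from the notation when possible. Write $\mathrm{opt}=f(\mathrm{OPT}_t)$, which we may assume is positive, and $\mathcal U=\sum_jU_j$. The variable $\mathcal U$ is bounded, since $0\le U_j\le kK^{j+1}$ and $U_j=0$ once $K^{j-1}\ge \mathrm{opt}$.

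We first show that the levels hold half of the optimum. Let $z_j=kK^{j+1}$ if $kK^{j+2}<\mathrm{opt}$, and $z_j=0$ otherwise. Then $\sum_jz_j\le\varepsilon\,\mathrm{opt}$. The first lemma says that each level is always close to a local optimum.

**Lemma 4.1.** *For every level $j$ and every independent $O\subseteq X_t$,*
$$(1-\varepsilon)\,g_j^{\Lambda_j}(O\mid T_j)\le a_j+\varphi_j|O|+O(\varepsilon)U_j+z_j .$$

*Proof.* If $z_j>0$, the left side is at most $k\Lambda_j\le z_j$. Otherwise every $o\in O$ has $f(o)\le kK^{j+2}$. Omit the index $j$. Let $s\le t$ be the last ring, let $h=g_s^\Lambda$, and let $Y,S,S'$ be the sets computed at that ring. By Lemma 3.2, both $W(s)$ and $a$ are $O(U(t))$.

Lemma 3.1(1) gives $\varphi|S|\le g_s^H(S)$, so Lemma 3.2(2) gives $g_s^H(S)\le6W(s)$. Since $S'$ is an $H$-core and $\Lambda=\eta H$,
$$h(S\mid S')\le\Lambda|S\setminus S'|\le6\eta W(s).$$

We claim that $h(S\mid T)=O(\varepsilon)U(t)$. If $S'$ was installed, this is the last inequality. Otherwise both tests failed, so
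$$P_s(S)\le P_s(S')+6\eta W(s)\le b+\eta a+6\eta W(s),\qquad P_s(T\cap X_s)\ge b-\eta a .$$
By Lemma 3.1(2), $h(S\mid T)\le h(S\mid T\cap X_s)\le(2\eta a+6\eta W(s))/\varepsilon$. This proves the claim.

Since $h(T)\le(1+\eta)a$, the claim also gives $h(S)\le a+O(\varepsilon)U(t)$. The set $O'=O\cap X_s$ lies in $Y$, so Lemma 3.1(3) yields
$$(1-\varepsilon)h(O'\mid T)\le h(S\mid T)+(1-\varepsilon)h(O'\mid S)\le a+\varphi|O|+O(\varepsilon)U(t).$$
Finally, $|O\setminus O'|\le t-s$ and $|g_t^\Lambda-h|\le\delta(s,t]$. Thus $g_t^\Lambda(O\mid T)$ exceeds $h(O'\mid T)$ by at most $2\sigma(s,t]\le4\eta U(t)$. ∎

These guarantees add up over consecutive levels.

**Lemma 4.2.** *Let $p\le q$ and let $O\subseteq X_t$ be independent. Let $w$ be a $g_p$-feasible vector on $O$ with all entries in $I_p\cup\dots\cup I_q$. Then*
$$(1-2\varepsilon)\,w(O)\le\sum_{j=p}^q y_j,\qquad\text{where } y_j=2a_j+O(\varepsilon)U_j+z_j .$$

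*Proof.* Let $O_j=\{o\in O:w(o)\in I_j\}$. Let $B_j$ be a $\Lambda_j$-core of $O_j\cup T_j$ with respect to $g_j$, and let $A_j=O_j\cap(B_j\cup T_j)$. Using $B_j\cap T_j$ as a candidate in the minimum that defines $g_j^{\Lambda_j}(T_j)$, and then submodularity, we get
$$g_j^{\Lambda_j}(O_j\mid T_j)\ge g_j(B_j)-g_j(B_j\cap T_j)+\Lambda_j|O_j\setminus A_j|\ge g_{j+1}(A_j)+w(O_j\setminus A_j).$$
Feasibility and submodularity also give
$$w\Big(\bigcup_{j=p}^qA_j\Big)\le g_p\Big(\bigcup_{j=p}^q(A_j\cup T_j)\Big)\le\sum_{j=p}^q\big(g_j(T_j)+g_{j+1}(A_j)\big).$$
Hence $w(O)\le\sum_{j=p}^q\big(g_j(T_j)+g_j^{\Lambda_j}(O_j\mid T_j)\big)$. Multiply by $1-\varepsilon$ and apply Lemma 4.1. The statement follows from $g_j(T_j)\le a_j+8\eta U_j$ and $\varphi_j|O_j|\le\eta\,w(O_j)$. ∎

Next we bound the loss from merging the levels and from lagging behind the target. The *backlog* $N_j$ is the number of pairs of level at least $j$ in $G\setminus Z$ after operation $t$.

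**Lemma 4.3.** *We have $\sum_ja_j\le \mathrm{opt}+O(\eta)\,\mathcal U$. Moreover, for every set $J$ of levels,*
$$f(\mathrm{ALG}_t)\ge\sum_{j\in J}(a_j-H_jN_j)-O(\eta)\,\mathcal U .$$

*Proof.* For any sets $A_j\subseteq T_j\cap X_t$, submodularity gives $f(\bigcup_jA_j)\ge\sum_jg_j(A_j)$. Each term is nonnegative, and by Lemma 3.2,
$$g_j(A_j)\ge g_j^{H_j}(A_j)\ge a_j-8\eta U_j-H_j\,|(T_j\cap X_t)\setminus A_j| .$$
Since $T_j$ is independent, the greedy basis rejects at most $\sum_{i>j}|T_i|$ pairs of level $j$. By (2),
$$\sum_jH_j\sum_{i>j}|T_i|\le2\eta\sum_i\varphi_i|T_i|\le12\eta\,\mathcal U .$$
For the first statement, let $A_j$ consist of the elements of level $j$ in $G$. Their union is independent, so its value is at most $\mathrm{opt}$. For the second, use $G\cap Z$ in place of $G$. This loses at most $N_j$ further elements of level $j$. ∎

For $q\le j$, define $U_j^{(q)}$ like $U_j$, but with $g_q$ in place of $g_j$. It depends only on the random variables of the levels below $q$. Since $g_j\le g_q\le g_j+\sum_{i=q}^{j-1}g_i(T_i)$, Lemma 3.2 gives
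$$U_j\le U_j^{(q)}\le7\sum_{i=q}^jU_i.\tag{3}$$

**Lemma 4.4.** *We have $\mathbb E[\mathcal U]=O(\mathrm{opt})$ and $\mathbb E\big[\sum_ja_j\big]\ge(1/2-O(\varepsilon))\,\mathrm{opt}$.*

*Proof.* Fix $j$ and condition on the levels below $j-1$. Apply (1) to a maximizer of $U_j^{(j-1)}$, and discard the entries that are at most $K^{j-1}$. This leaves a $g_{j-1}$-feasible vector with entries in $(K^{j-1},K^{j+1}]$ and total weight at least $U_j^{(j-1)}$.

The vector does not depend on $c_{j-1}$ or $c_j$. Thus each entry lies in $I_{j-1}\cup I_j\cup I_{j+1}$ with probability $1-\varepsilon$. Applying Lemma 4.2 to these entries and using (3),
$$(1-\varepsilon)(1-2\varepsilon)\,\mathbb E[U_j]\le \mathbb E[y_{j-1}+y_j+y_{j+1}].$$
By Lemma 4.3, $\sum_jy_j\le3\,\mathrm{opt}+O(\varepsilon)\,\mathcal U$. Summing over $j$ gives $\mathbb E[\mathcal U]\le12\,\mathrm{opt}+O(\varepsilon)\,\mathbb E[\mathcal U]$, which proves the first statement.

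For the second, let $w$ consist of the positive marginals of $\mathrm{OPT}_t$ along a fixed ordering. Each entry avoids the gaps with probability $1-\varepsilon$. Apply Lemma 4.2 to these entries, with $p,q$ chosen so that $g_p=f$ and all of them are covered. We get
$$(1-\varepsilon)(1-2\varepsilon)\,\mathrm{opt}\le \mathbb E\Big[\sum_jy_j\Big]\le2\,\mathbb E\Big[\sum_ja_j\Big]+O(\varepsilon)\,\mathrm{opt}.\qquad∎$$

It remains to bound the backlog. For integers $\ell\ge1$, let $R_i(\ell)=r_i(t-\ell,t]$ and $D_i(\ell)=\delta_i(t-\ell,t]$, so that $D_{i+1}=D_i+R_i$. We call level $p$ *calm* if
$$D_p(\ell)\le\ell K^{p+1}\quad\text{for all }\ell\ge1 .$$
Let $J$ be the set of levels $j$ such that level $j+3$ is calm. The random clocks ensure that the other levels carry little value.

**Lemma 4.5.** *We have $\mathbb E\big[\sum_{j\notin J}a_j\big]=O(\eta)\,\mathrm{opt}$.*

*Proof.* Let $\xi_i$ be the fractional part of the clock of level $i$ at time $t$. Conditioned on all lower levels, it is uniform in $[0,1)$. We first show that, for all $\ell$,
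$$R_i(\ell)\le\frac{52}{\eta\,\xi_i}\big(\ell K^{i+1}+D_i(\ell)\big).\tag{4}$$

Consider a ring $u\in(t-\ell,t]$. Let $L$ consist of the steps from $u$ to the next ring, both included, or from $u$ to $t$ if $u$ is the last ring. Write $\sigma_i(L)=\sum_{v\in L}\sigma_i(v)$. The steps of $L$ advance the clock by at least $\xi_i$, so some $v\in L$ has $W_i(v)\le\sigma_i(L)/(\eta\xi_i)$. By Lemma 3.2,
$$r_i(u)\le7W_i(u-1)+6W_i(u)\le13\big(W_i(v)+\sigma_i(L)\big)\le\frac{26\,\sigma_i(L)}{\eta\,\xi_i}.$$
Each step lies in at most two such intervals, and (4) follows.

Let $x_i=\sup_\ell D_i(\ell)/(\ell K^{i+1})$ and $\zeta_i=105/(\eta K\xi_i)$. By (4), $x_{i+1}\le\zeta_i\max\{1,x_i\}$. All sufficiently low levels have $x_i=0$ and are calm. So if level $p$ is not calm, there is a highest calm level $p-m$ below it, and
$$\zeta_{p-m}\cdots\zeta_{p-1}\ge x_p>1 .$$
Conditioned on the levels below $i$, the mean of $\sqrt{\zeta_i}$ is $2\sqrt{105/(\eta K)}\le\eta$. By iterated conditioning and Markov's inequality, for each fixed $m$ the product exceeds $1$ with probability at most $\eta^m$, conditioned on the levels below $p-m$.

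Take $p=j+3$. We have $a_j\le6U_j^{(j-m)}$, and this upper bound is determined by the levels below $p-m$. A union bound over $m$ and (3) give
$$\mathbb E[a_j\mathbf 1_{\{j\notin J\}}]\le\sum_{m\ge1}6\eta^m\,\mathbb E\big[U_j^{(j-m)}\big]\le42\sum_{m\ge1}\eta^m\sum_{i=j-m}^j\mathbb E[U_i].$$
The sum over $j$ is at most $42\sum_{m\ge 1}(m+1)\eta^m\,\mathbb E[\mathcal U]=O(\eta)\,\mathrm{opt}$. ∎

The next lemma is where the factor $\log k$ disappears. It bounds the changes of all levels above a calm one together.

**Lemma 4.6.** *Let level $p$ be calm, and define*
$$V(\ell)=\sum_{i\ge p}\frac{R_i(\ell)}{K^{i+1}},\qquad\mu=\sum_{i\ge p}\frac{U_i(t)}{K^{i+1}} .$$
*Then $V(\ell)\le16\eta^{-3}(\ell+\mu)$ for all $\ell\ge1$.*

*Proof.* Suppose first that $\ell\ge\mu$. Let $s=\max\{0,t-\ell\}$ and fix a level $i\ge p$.

*The damage at time $s$.* We claim that
$$\Delta_i(s)\le\eta\,a_i(s)+d_i(t-2\ell,s].\tag{5}$$
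This is trivial if $t<2\ell$. Otherwise consider any $v\in(t-2\ell,s]$. Since $g_{i,v}\le g_{p,v}$ and $g^{c\lambda}\le cg^\lambda$, we have $U_i(v)\le K^{i-p}U_p(v)$. Calmness then gives
$$\frac{W_i(v)}{K^{i+1}}\le\frac{U_p(v)}{K^{p+1}}\le\frac{U_p(t)+\sigma_p(t-2\ell,t]}{K^{p+1}}\le\mu+4\ell\le5\ell .$$
Each of these $\ell$ steps therefore advances clock $i$ by at least $1/\ell$, so the level rings in one of them. Right after a ring we have $\Delta_i\le\eta a_i$. This proves (5).

*The first set.* Let $T^0,\dots,T^m$ be the sets that level $i$ holds from time $s$ to time $t$, with stored values $a^\nu$ and $b^\nu$. Let $n_i$ count the deletions in $(t-2\ell,t]$ charged to level $i$. Let $n_i'$ count the elements deleted in $(s,t]$ whose lowest level at time $s$ was $i$. Then $\sum_i(n_i+n_i')\le3\ell$, and
$$E_i:=d_i(t-2\ell,t]\le K^{i+1}n_i+D_i(2\ell).$$
Elements of $F_i(s)$ have zero marginals under $g_{i,s}^{H_i}$. Hence (5) and Lemma 3.2 give
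$$\begin{aligned}(1-\eta)a^0&\le g_{i,s}^{H_i}(T^0\cap X_s)+d_i(t-2\ell,s]\\&\le g_{i,t}^{H_i}(T^0\cap X_t)+H_in_i'+E_i\\&\le5U_i(t)+\eta a^0+K^{i+1}n_i'+E_i .\end{aligned}$$
So $a^0=O(U_i(t)+K^{i+1}n_i'+E_i)$.

*The later sets.* Call an index $\nu$ *terminal* if $\nu=m$ or $T^\nu$ expired. We have $a^m\le6U_i(t)$. An expired set with $0<\nu<m$ received damage more than $\eta a^\nu$ within $(s,t]$. The values $a^\nu$ of the terminal indices therefore sum to at most $a^0+6U_i(t)+E_i/\eta$.

Every other index satisfies $b^{\nu+1}>b^\nu+\eta a^\nu$. Recall that $0\le b^\nu\le a^\nu$. By telescoping, the values in a maximal run of non-terminal indices sum to at most $1/\eta$ times the value of the terminal index that follows the run.

By Lemma 3.2(3) and (5), $R_i(\ell)\le2\sum_\nu a^\nu+\eta a^0+E_i$. Altogether,
$$R_i(\ell)\le O(\eta^{-2})\big(U_i(t)+K^{i+1}n_i'+E_i\big)\le\eta^{-3}\big(U_i(t)+K^{i+1}(n_i+n_i')+D_i(2\ell)\big).$$

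*Summing over levels.* We have $D_i=D_p+\sum_{p\le i'<i}R_{i'}$, so calmness gives
$$\sum_{i\ge p}\frac{D_i(2\ell)}{K^{i+1}}\le4\ell+\frac2K\,V(2\ell).$$
It follows that
$$V(\ell)\le\eta^{-3}\Big(\mu+7\ell+\frac2KV(2\ell)\Big)\le8\eta^{-3}\ell+\frac14V(2\ell).$$
The function $V$ is constant for $\ell\ge t$, so iterating gives $V(\ell)\le16\eta^{-3}\ell$. For $\ell<\mu$, apply this bound to $\ell+\lfloor\mu\rfloor$ and use that $V$ is nondecreasing. ∎

**Theorem 4.7.** *Value-Levels is a $(1/2-O(\varepsilon))$-approximation for fully dynamic monotone submodular maximization over any matroid, and it is $(4\varepsilon^{-30/\varepsilon}+1)$-consistent.*

*Proof.* Steps 2 and 3 keep $Z$ independent and active. They change at most $4K^5+1$ elements, and $K^5=\varepsilon^{-30/\varepsilon}$.

For the approximation, consider the part of $G$ at levels at least $j$. It is the greedy basis of the pairs of those levels. Adding or removing one pair brings at most one new pair into a greedy basis. So does deleting all copies of one element: first remove the copies outside the basis, which changes nothing, and then the remaining one. An installation at level $i$ and time $u$ adds and removes at most $r_i(u)/\varphi_i$ pairs, by Lemma 3.2(3). Step 3 serves higher levels first and never removes a pair of the target. Therefore
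$$N_j(u)\le\max\Big\{0,\ N_j(u-1)+1+\sum_{i\ge j}\frac{r_i(u)}{K^{i-1}}-2K^5\Big\}.$$

Let $j\in J$ and suppose $N_j(t)>0$. Let $t-\ell$ be the last time at which $N_j$ was zero. Level $p=j+3$ is calm, so Lemma 4.6 gives
$$N_j(t)\le\ell+\frac{D_p(\ell)}{K^{j-1}}+K^2V(\ell)-2K^5\ell\le16\eta^{-3}K^2\sum_{i\ge j+3}\frac{U_i}{K^{i+1}} .$$
Since $H_j\le K^{j+1}$, we obtain $\sum_{j\in J}H_jN_j\le32\eta^{-3}\mathcal U/K\le\eta\,\mathcal U$. Lemmas 4.3, 4.4 and 4.5 now give
$$\mathbb E[f(\mathrm{ALG}_t)]\ge \mathbb E\Big[\sum_ja_j\Big]-\mathbb E\Big[\sum_{j\notin J}a_j\Big]-O(\eta)\,\mathbb E[\mathcal U]\ge\Big(\frac12-O(\varepsilon)\Big)\mathrm{opt}.\qquad∎$$

**Update time.** Each element can enter $O(\log(2k))$ levels. We start simulating a level when its first such element arrives, and recover its state by replaying the stream. In every call to Search, the cap is at most $K^2$ times the floor $\varphi$, and each insertion move raises $P$ by at least $\varepsilon\varphi$. A call thus makes $O(kK^2/\varepsilon)$ moves. For fixed $\varepsilon$, the running time is polynomial in $n$ and $k$, regardless of the range of values of $f$.

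### 4.2 A Matching Lower Bound

Our instance forces a sequence of blind choices, in the spirit of the $1/2$ barriers for online welfare maximization (Kapralov et al., 2013) and streaming (Feldman et al., 2023). As in Dütting et al. (2025), we split each option into many elements, so that changing a choice is slow. A matroid lets us do this at many scales at once.

**Theorem 4.8.** *Let $p\ge2$ and $C\ge1$ be integers. For every randomized $C$-consistent algorithm, there is an insertion-only instance on which its ratio is at most $1/2+1/p$. The instance has a weighted coverage function and a partition matroid of rank at most $2(32Cp^2)^{p-1}$.*

*Proof.* Let $N=4p$ and $k_i=(2CN^2)^{p-i}$ for $i\in[p]$. Part $i$ has capacity $k_i$ and contains the elements $(i,c,l)$ with $c\in[N]$ and $l\in[k_i]$. The parts arrive in the order $1,\dots,p$. Draw hidden indices $\gamma_1,\dots,\gamma_p\in[N]$ uniformly and independently, and call the elements $(i,\gamma_i,l)$ *special*.

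The universe to be covered is a finite probability space with independent variables $B_{i,c}$ and $L_{i,c}$. The variable $B_{i,c}$ is Bernoulli with mean $q_i=1/(p-i+1)$, and $L_{i,c}$ is uniform in $[k_i]$. Let $Q$ be the first $i$ with $B_{i,\gamma_i}=1$, which is uniform in $[p]$. Element $(i,c,l)$ covers the event
$$\{Q\ge i,\ B_{i,c}=1,\ L_{i,c}=l\},$$
and $f(S)$ is the probability covered by $S$. The special elements form an independent set of value $1$.

Consider an independent set with $x_{i,c}k_i$ elements of type $(i,c)$, so that $\sum_cx_{i,c}\le1$. Its special elements cover probability $\sum_ix_{i,\gamma_i}/p$. Given $Q=j$, its other elements all miss with probability
$$\prod_{i\le j}\prod_{c\ne\gamma_i}(1-q_ix_{i,c})\ge\prod_{i\le j}(1-q_i)=1-\frac jp .$$
Its value is therefore at most $\frac12+\frac1{2p}+\frac1p\sum_ix_{i,\gamma_i}$.

The restriction of $f$ to the first $i$ parts depends only on $\gamma_1,\dots,\gamma_{i-1}$. So when part $i$ has arrived, the algorithm's solution has $\mathbb E[x_{i,\gamma_i}]\le1/N$. At most $k_i/(CN)$ insertions remain, and they raise $x_{i,\gamma_i}$ by at most $1/N$. The final expected value is at most $\frac12+\frac1{2p}+\frac2N=\frac12+\frac1p$. Some fixed choice of the hidden indices satisfies the same bound. ∎

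Take $p=\lfloor1/\varepsilon\rfloor+1$, and pad the matroid to rank $k$ with worthless elements. It follows that a $(1/2+\varepsilon)$-approximation requires consistency $\Omega(\varepsilon^2k^\varepsilon)$.

## 5 Cardinality Constraint

Under a cardinality constraint, we can reserve room for recent elements, and a single time scale suffices. Following Dütting et al. (2025), a routine $\mathcal A$ is *$\alpha$-addition-robust* if, given a set $X$ and a budget $\kappa$, it returns a random $A\subseteq X$ with $|A|\le\kappa$ such that
$$\mathbb E[f(A\cup R)]\ge\alpha\max\{f(S):S\subseteq X\cup R,\ |S|\le\kappa\}$$
for every fixed $R$ disjoint from $X$. We use two known routines. Fu et al. (2026) give a polynomial-time one with $\alpha=2-\sqrt2$, which they call a robust core. Dütting et al. (2025) give one with unlimited computation for every $\alpha<2/3$.

We make any such routine robust to deletions too. As in deletion-robust coresets (Zhang et al., 2022), a few important elements are set aside. We find them by running $\mathcal A$ repeatedly and recording how much it relies on each element.

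> **Algorithm Reserve** (set $X$, budget $\kappa$, number of rounds $N$)
>
> 1. Give every element load $0$.
> 2. For $r=1,\dots,N$:
>    - Let $Q_r$ be the set of elements of load at least $1$, and let $A_r=\mathcal A(X\setminus Q_r,\kappa)$.
>    - Let $w_r$ be the marginals of $A_r$ along a fixed ordering, divided by $f(A_r)$. Set $w_r=0$ outside $A_r$, and everywhere if $f(A_r)=0$.
>    - Add $w_r$ to the loads.
> 3. Return $A_r\cup Q_r$ for a uniformly random $r\in[N]$.

We call Reserve at randomly shifted checkpoints and move gradually to its output, as in the checkpoint scheme of Dütting et al. (2025). The schedule and the proof are in Appendix A.2.

**Theorem 5.1.** *Every $\alpha$-addition-robust routine yields a fully dynamic $(\alpha-5\varepsilon)$-approximation for cardinality constraints that is $O(\varepsilon^{-3})$-consistent. In particular, the ratio $2-\sqrt2-O(\varepsilon)$ is achievable in polynomial time, and $2/3-O(\varepsilon)$ with unlimited computation.*

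**Update time.** The algorithm makes an amortized $O(1/\varepsilon)$ calls to $\mathcal A$ per operation, plus the at most $\varepsilon k$ calls of its first checkpoint.

## References

- E. Balkanski, P. Dütting, F. Fusco, S. Lattanzi, A. Norouzi-Fard, O. Svensson, M. Zadimoghaddam. Consistent submodular maximization with full foresight. arXiv:2611.06223, 2026.
- K. Banihashem, S. Goudarzi, M. Hajiaghayi, P. Jabbarzade, M. Monemizadeh. From linear to polylogarithmic: Dynamic submodular maximization over matroids. arXiv:2610.35131, 2026.
- N. Buchbinder, J. Naor, D. Wajc. Chasing submodular objectives, and submodular maximization via cutting planes. Preprint, 2025.
- A. Chakrabarti, S. Kale. Submodular maximization meets streaming: Matchings, matroids, and more. *Math. Program.*, 2015.
- T.-H. H. Chan, Z. Huang, S. H.-C. Jiang, N. Kang, Z. G. Tang. Online submodular maximization with free disposal. *ACM Trans. Algorithms*, 2018.
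- P. Dütting, F. Fusco, S. Lattanzi, A. Norouzi-Fard, M. Zadimoghaddam. Consistent submodular maximization. *ICML*, 2024.
- P. Dütting, F. Fusco, S. Lattanzi, A. Norouzi-Fard, O. Svensson, M. Zadimoghaddam. The cost of consistency: Submodular maximization with constant recourse. *STOC*, 2025. arXiv:2412.02492.
- P. Dütting, F. Fusco, S. Lattanzi, A. Norouzi-Fard, O. Svensson, M. Zadimoghaddam. A general framework for dynamic consistent submodular maximization. *ICML*, 2026. arXiv:2606.04946.
- J. Edmonds. Submodular functions, matroids, and certain polyhedra. *Combinatorial Structures and Their Applications*, 1970.
- M. Feldman, G. Kehne, R. Levin, S. Sarkar. Dynamic contention resolution schemes. arXiv:2609.21993, 2026.
- M. Feldman, P. Liu, A. Norouzi-Fard, O. Svensson, R. Zenklusen. Streaming submodular maximization under matroid constraints. *ICALP*, 2022.
- M. Feldman, A. Norouzi-Fard, O. Svensson, R. Zenklusen. The one-way communication complexity of submodular maximization with applications to streaming and robustness. *J. ACM*, 2023.
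- M. L. Fisher, G. L. Nemhauser, L. A. Wolsey. An analysis of approximations for maximizing submodular set functions II. *Math. Program. Study*, 1978.
- S. Fu, Q. Zhang, D. Tao. A sharp barrier of consistent submodular maximization: Any improvement over $2-\sqrt2$ entails exponential queries or linear recourse. arXiv:2609.09986, 2026.
- A. Gupta, R. Levin. Fully-dynamic submodular cover with bounded recourse. *FOCS*, 2020.
- M. Gupta, R. Peng. Fully dynamic $(1+\varepsilon)$-approximate matchings. *FOCS*, 2013.
- M. Kapralov, I. Post, J. Vondrák. Online submodular welfare maximization: Greedy is optimal. *SODA*, 2013.
- A. Schrijver. *Combinatorial Optimization: Polyhedra and Efficiency*. Springer, 2003.
- G. Zhang, N. Tatti, A. Gionis. Coresets remembered and items forgotten: Submodular maximization with deletions. *ICDM*, 2022.

## A Missing Proofs

### A.1 The Framework

*Proof of Lemma 3.1.* Every move increases $P$, so the routine terminates.

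(1) No drop is available at the end, so $h(A)\ge\sum_{e\in A}h(e\mid S-e)\ge\varphi|A|$.

(2) The current set is always contained in the union of $S_0$ and the elements inserted so far. By submodularity, $h(S\mid S_0)$ is at most the sum of the marginals that the inserted elements had when they were inserted. Each such marginal is at most $1/\varepsilon$ times the gain in $P$ of its move.

(3) We use the bijective exchange property of matroid bases (Schrijver, 2003, Chapter 39). It gives an injection $\pi$, from the elements of $O\setminus S$ spanned by $S$ into $S$, such that each $S+o-\pi(o)$ is independent.

Let $o\in O\setminus S$. If $h(o\mid S)<\varphi$ or $S+o$ is independent, then $(1-\varepsilon)h(o\mid S)\le\varphi$, because no move is available. Otherwise, swapping $o$ with $\pi(o)$ would gain at least $h(o\mid S)-h(\pi(o)\mid S-\pi(o))$. So $(1-\varepsilon)h(o\mid S)\le h(\pi(o)\mid S-\pi(o))$. Sum over $o$, and use $h(O\mid S)\le\sum_oh(o\mid S)$ and $\sum_{e\in S}h(e\mid S-e)\le h(S)$. ∎

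*Proof of Lemma 3.2.* Let $j$ be the level.

(1) Put $F=F_j(t-1)$ and $F'=F_j(t)$. Add the sets $T_i(t)$ with $i<j$ to $F$, in increasing order of $i$. An unchanged set contributes nothing, and a newly installed one contributes at most $a_i(t)\le r_i(t)$. So $f(F'\mid F)\le\delta(t)$. Symmetrically, $f(F\mid F')\le\delta(t)$, since a replaced set contributes at most $g_{i,t-1}(T_i(t-1))\le r_i(t)$. For every $S$ we have $f(S\mid F)\le f(F'\mid F)+f(S\mid F')$, and the same with $F$ and $F'$ exchanged. This gives $|g_t-g_{t-1}|\le\delta(t)$.

One insertion or deletion changes the maximum that defines $U$ by at most $K^{j+1}$. Hence $|U(t)-U(t-1)|\le\sigma(t)$.

Let $h$ and $B$ be as in the definition of $W(t)$. Lemma 3.1(1) gives $h(B)/2\le h(B)-K^{j-1}|B|\le U(t)$, so $W(t)\le U(t)$ by induction. The last inequality follows from $W(u-1)\le W(u)+\sigma(u)$.

(2) By Lemma 3.1(3) and $h(B)\le2W(t)$,
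$$g_t^H(O)\le h(O)\le h(B)+\frac{h(B)+2K^{j-1}|O|}{1-\varepsilon}\le5W(t)+3K^{j-1}|O| .$$
Finally, $3K^{j-1}\le3\eta^2\varphi\le\eta\varphi$.

(3) At installation, $T\subseteq X_t$ is an $H$-core, so $a=g_t(T)=g_t^H(T)$. Lemma 3.1(1) gives $\varphi|T|\le g_t^\Lambda(T)\le a$. So all statements hold with $\Delta=0$.

Consider a later step $u$. A deletion charged to this level lowers the values of the active part of $T$ under $g_{u-1}^H$ and $P_{u-1}$ by at most $H$. Any other deleted element of $T$ lies in $F_j(u-1)$, so removing it lowers neither value. Passing from $g_{u-1}$ to $g_u$ changes each of the three quantities by at most $\delta(u)$. These losses are covered by the increase $d(u)$ of $\Delta$.

(4) The level rings at time $1$, since $W(1)\le K^{j+1}$, so $s$ exists. The clock advances by less than $1$ during $(s,t]$. Hence every advance in this interval equals $\sigma(u)/(\eta W(u))$, and
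$$\sigma(s,t]\le\eta\max_{s\le u\le t}W(u)\le\eta\big(W(t)+\sigma(s,t]\big).$$
This gives $\sigma(s,t]\le2\eta W(t)$ and $W(s)\le(1+2\eta)W(t)$.

After the ring at $s$ we have $\Delta\le\eta a$. Parts (2) and (3) at time $s$ give $(1-\eta)a\le5W(s)+\eta a$, so $a\le6W(t)$. Finally, $\Delta(t)\le\eta a+\sigma(s,t]\le8\eta W(t)$, and $g_t(T)\le a+\Delta(t)\le7W(t)$. ∎

### A.2 Cardinality Constraint

We first show that the output of Reserve withstands both kinds of operations.

**Lemma A.1.** *The output $B$ of Reserve has at most $\kappa+N$ elements. Fix $D\subseteq X$ and a set $R$ disjoint from $X$. Let $v$ be the largest value of a set of at most $\kappa$ elements of $(X\setminus D)\cup R$. Then*
$$\mathbb E[f((B\setminus D)\cup R)]\ge(\alpha-2|D|/N)\,v .$$

*Proof.* Each round adds total load at most $1$, so $|Q_r|\le N$. An element receives no more load once its load reaches $1$. Hence all loads stay below $2$, and $\sum_rw_r(D)\le2|D|$.

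Condition on the rounds before $r$. This fixes the set $R_r=(Q_r\setminus D)\cup R$, which is disjoint from $X\setminus Q_r$. Let $v_r$ be the largest value of a set of at most $\kappa$ elements of $(X\setminus Q_r)\cup R_r$. Then $v_r\ge v$ and $v_r\ge f(A_r)$. By submodularity,
$$f(A_r\cup R_r)-f((A_r\setminus D)\cup R_r)\le f(A_r)-f(A_r\setminus D)\le w_r(D)f(A_r)\le w_r(D)\,v_r .$$
Let $\omega_r$ be the conditional mean of $w_r(D)$. By addition robustness, the conditional mean of $f((A_r\setminus D)\cup R_r)$ is at least $(\alpha-\omega_r)v_r$. It is also nonnegative, so it is at least $(\alpha-\omega_r)v$. Take expectations and average over $r$. ∎

*Proof of Theorem 5.1.* If $k<\varepsilon^{-3}$, output $\mathcal A(X_t,k)$ at every step. Otherwise set
$$b=\lfloor\varepsilon^3k\rfloor,\qquad d=b/\varepsilon,\qquad N=d/\varepsilon,\qquad\kappa=k-N-2d\ge(1-2\varepsilon)k .$$
Place checkpoints at times $\tau,\tau+d,\tau+2d,\dots$, where $\tau$ is uniform in $[d]$. Before the first checkpoint, output $X_t$.

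At a checkpoint $s$, compute $B=\text{Reserve}(X_s,\kappa,N)$. During the $b$ steps starting at $s$, move a set $B'$ from $\mathrm{ALG}_{s-1}$ to $B$. Make at most $\lceil2k/b\rceil$ changes per step, with all removals before all additions. At every time $t\in[s,s+d)$, output
$$\mathrm{ALG}_t=(B'\cap X_t)\cup(X_t\setminus X_s).$$
We always have $|B'|\le\kappa+N+d$, so the solution has at most $k$ elements. The consistency is $O(k/b)=O(\varepsilon^{-3})$.

A fixed time $t$ lies in a transition with probability at most $b/d=\varepsilon$. Condition on a value of $\tau$ for which it does not. If $t<\tau$, the solution is optimal. Otherwise let $s$ be the last checkpoint, and apply Lemma A.1 with $D=X_s\setminus X_t$ and $R=X_t\setminus X_s$. Here $|D|\le d=\varepsilon N$, and submodularity gives $v\ge(\kappa/k)f(\mathrm{OPT}_t)$. We may assume $\alpha\ge5\varepsilon$, and conclude that
$$\mathbb E[f(\mathrm{ALG}_t)]\ge(1-\varepsilon)(\alpha-2\varepsilon)(1-2\varepsilon)f(\mathrm{OPT}_t)\ge(\alpha-5\varepsilon)f(\mathrm{OPT}_t).\qquad∎$$
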